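# The classification of simple $p$-local compact groups of positive rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a simple saturated fusion system over an infinite discrete $p$-toral group $S$ either comes from a connected $p$-compact group, or has $p$ odd and maximal torus of index $p$ in $S$. More generally, every $p$-local compact group has an identity component, which is a central product of systems of these two kinds.

## 1. Introduction

A $p$-local compact group [BLO1] is determined by a saturated fusion system $\mathcal F$ over a discrete $p$-toral group $S$ [LL]. Let $T$ be the identity component of $S$. Following [GLR], for $S$ infinite we call $\mathcal F$ *simple* if every proper normal subsystem is over a finite group. This includes the systems with no proper nontrivial normal subsystem.

González [Go] posed the classification of $p$-local compact groups as an open problem. The best previous results are these.

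- Connected $p$-compact groups are classified [AGMV, AG, Mø].
- González [Go] treated rank one. In that case he constructed an "irreducible component", the analogue of the identity component of a Lie group.
- González, Lozano and Ruiz [GLR] found, for each odd $p$, a simple example with $|S:T|=p$ that comes from no compact Lie group and no $p$-compact group.
- Oliver and Ruiz [OR], using [COS], classified the systems with no proper nontrivial normal subsystem, assuming that $S$ has an abelian subgroup of index $p$.
- Broto, Levi and Oliver [BLO3] restricted the Weyl groups of systems that are limits of fusion systems of finite groups.

Our results need no assumption on the structure of $S$ or on realizability.

**Theorem A.** *Let $\mathcal F$ be a simple saturated fusion system over an infinite discrete $p$-toral group $S$. Then*

*(i) $\mathcal F$ is the fusion system of a connected $p$-compact group, or*

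*(ii) $p$ is odd and $|S:T|=p$.*

*If $p=2$, then $\mathcal F$ comes from a compact connected Lie group or from $\mathrm{DI}(4)$. If $p=3$, the only system that fails (i) is the rank two example of [GLR].*

Together with [AGMV, AG, Mø] and [OR], this completes the classification of the infinite systems with no proper nontrivial normal subsystem. Theorem A follows from a structure theorem for all $p$-local compact groups.

**Theorem B.** *Let $\mathcal F$ be any saturated fusion system over a discrete $p$-toral group $S$.*

*(a) The elements of $S$ that are $\mathcal F$-conjugate into $T$ form a subgroup $S^\circ$.*

*(b) There is a smallest normal subsystem $\mathcal F^\circ$ containing $T$. It is a system over $S^\circ$, and $(\mathcal F^\circ)^\circ=\mathcal F^\circ$.*

*(c) $\mathcal F^\circ$ is a central product of systems satisfying (i) or (ii). If $p=2$, it is the fusion system of $G\times \mathrm{DI}(4)^m$ for a compact connected Lie group $G$ and some $m\ge0$.*

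The main new ingredient is Theorem 3.1. It shows that all fusion not visible in $N_{\mathcal F}(T)$ comes from copies of $SL_2(p)$ attached to subtori of rank $p-1$. These play the role of root $SU(2)$'s, or of Aschbacher's fundamental subgroups [As]. When $|S:T|=p$ they appear in [OR]. To identify the normalizer of the torus we use ideas from [Ti] and [DW]. We appeal to the classification of finite simple groups only in Proposition 7.1, and only for $p\ge5$.

## 2. Preliminaries

Write $X_0$ for the identity component of a discrete $p$-toral group $X$. Put $T^+=C_S(T)$ and $W=\mathrm{Aut}_{\mathcal F}(T)$. An element or subgroup of $S$ is *toral* if it is $\mathcal F$-conjugate into $T$. Automorphism groups in $\mathcal F$ have a normal discrete $p$-torus of finite index, so Sylow theory and coprime action apply as for finite groups.

A saturated subsystem $\mathcal E$ over a strongly closed subgroup $R$ is *normal* [OR, §1] if the following hold.

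- $\mathrm{Aut}_{\mathcal F}(R)$ preserves $\mathcal E$.
- (Frattini condition.) Each $\mathcal F$-morphism between subgroups of $R$ is an $\mathcal E$-morphism followed by an element of $\mathrm{Aut}_{\mathcal F}(R)$.
- Each $\alpha\in\mathrm{Aut}_{\mathcal E}(R)$ extends in $\mathcal F$ to $RC_S(R)$ with $[\alpha,C_S(R)]\le Z(R)$.

We use these known facts.

**(F1)** [BLO1, §§1–3] Proper subgroups of discrete $p$-toral groups are proper in their normalizers. The group $W$ is finite and induces all morphisms between subgroups of $T$. Two morphisms that agree on a centric subgroup $Q$ differ by conjugation by an element of $Z(Q)$. There are finitely many classes of centric radical subgroups, and the automorphisms of the fully normalized ones generate $\mathcal F$.

**(F2)** [BLO2, 1.8, 2.2, 2.3] Given $\Omega\le\mathrm{Aut}_{\mathcal F}(Q)$, there is a morphism $\chi$, defined on $Q$ and on all elements of $N_S(Q)$ that act through $\Omega$, such that $\chi Q$ is fully centralized and $\mathrm{Aut}_S(\chi Q)$ contains a Sylow $p$-subgroup of $\chi\Omega\chi^{-1}$. Centralizer systems of fully centralized subgroups are saturated. A system is saturated if it satisfies the continuity axiom and every subgroup is conjugate to a fully automized, receptive one.

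**(F3)** [Go, §1], [BLO3, §1] Products of saturated systems, and their quotients by central subgroups, are saturated.

**(F4)** Let $N$ be the automorphism group of $T^+$ in the centric linking system [LL]. Then $S$ is a Sylow $p$-subgroup of $N$, $T^+$ is normal of finite index, $C_N(T^+)\le T^+$, and $N\to W$ is onto. The $\mathcal F$-morphisms between subgroups containing $T^+$ are exactly the conjugations by elements of $N$.

**(F5)** The fusion system of a connected $p$-compact group is saturated, has $T^+=T$, has the usual Weyl group as $W$, and has only toral elements ([BLO1, §10], [BLO3, §8], [GLR, §4.2]). For odd $p$, every finite $\mathbb Z_p$-reflection group occurs as such a Weyl group [AGMV].

A finite $p$-subgroup of $GL_d(\mathbb Q_p)$ is conjugate into $C_p\wr\Sigma_n$ acting on $\mathbb Q_p(\zeta_p)^n$, where $n=\lfloor d/(p-1)\rfloor$. So it is trivial if $d<p-1$, has order at most $p$ if $d<2(p-1)$, and is elementary abelian if $d<p(p-1)$.

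If $x$ acts on $T$ with order $p$, put $U_x=[T,x]$ and $C_x=C_T(x)_0$. Then
$$T=U_xC_x,\qquad U_x=[U_x,x],\qquad C_T(x)=C_xC_{U_x}(x).$$
Also $U_x\cong(\mathbb Z[\zeta_p]\otimes\mathbb Z/p^\infty)^m$, where $|C_{U_x}(x)|=p^m$. If $m=1$, the $x$-invariant subgroups of $U_x$ form a chain.

Call $x$ and $y$ *orthogonal* if $x$ centralizes $U_y$. In a finite group this relation is symmetric, and orthogonal elements commute. For odd $p$, two subgroups $\langle x\rangle,\langle y\rangle$ with $m=1$ in a finite $p$-subgroup of $\mathrm{Aut}(T)$ are equal or orthogonal, as one sees in $C_p\wr\Sigma_n$.

**Lemma 2.1.** *If $X$ is toral, some $\mathcal F$-morphism $XC_T(X)_0\to T$ is the identity on $C_T(X)_0$. In particular, toral elements of $T^+$ lie in $T$.*

*Proof.* The extension axiom shows that fully centralized conjugates of $X$ lie in $T$, and that a morphism to one of them extends to $XC_T(X)_0$. Correct this extension by an element of $W$. ∎

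## 3. Fusion outside the normalizer of the torus

Write $\bar\Gamma=\Gamma/\Phi(\Gamma)$.

**Theorem 3.1.** *Let $\mathcal F_0$ be a fusion system with $N_{\mathcal F}(T)\subseteq\mathcal F_0\subsetneq\mathcal F$. There are a centric subgroup $P\not\ge T$, normal subgroups $D\le Q=\Gamma_1\cdots\Gamma_kD$ of $P$, and a group $H\le\mathrm{Aut}_{\mathcal F}(P)$ not contained in $\mathcal F_0$, with these properties.*

*(a) Every $\mathcal F$-morphism whose domain has larger order than $P$ lies in $\mathcal F_0$. The group $Q$ is fully centralized, and $C_S(Q)\le P$.*

*(b) $P_0\le D\le T\cap Z(Q)$ and $Q/D=\prod\bar\Gamma_i$. The $\Gamma_i$ commute, $P$ permutes them transitively, and $N_P(\Gamma_i)$ acts trivially on $\bar\Gamma_i$.*

*(c) $\Gamma_i$ is $C_p^2$, or $Q_8$, or extraspecial of order $p^3$ and exponent $p$. The torus $U_i=[T,\Gamma_i]$ has rank $p-1$ and is centralized by $\Gamma_j$ for $j\ne i$. Also $P\cap U_i=\Gamma_i\cap T$ has index $p$ in $\Gamma_i$.*

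*(d) $H$ contains $\mathrm{Aut}_T(P)$, is trivial on $D$ and on $P/Q$, and normalizes each $\Gamma_i$. We have $O_p(H)\le\mathrm{Inn}(P)$, and $H/O_p(H)$ acts faithfully on each $\bar\Gamma_i$ as $SL_2(p)$.*

*(e) Some $\tau_i\in\mathrm{Aut}_{\mathcal F}(Q)$ normalizes $\Gamma_i$, is fixed-point-free on $\bar\Gamma_i$, and is trivial on the other $\Gamma_j$.*

*Proof.* **Step 1: the choice of $P$ and $Q$.** Choose $P$ fully normalized, centric and radical, of maximal order such that $G=\mathrm{Aut}_{\mathcal F}(P)$ differs from $M=\mathrm{Aut}_{\mathcal F_0}(P)$. By (F1), the first sentence of (a) holds. Also $T\not\le P$, so $\mathrm{Aut}_T(P)\not\le\mathrm{Inn}(P)$.

An element of $G$ that conjugates a nontrivial subgroup of $\mathrm{Out}_S(P)$ into $\mathrm{Out}_S(P)$ extends beyond $P$, and so lies in $M$. Thus $M/\mathrm{Inn}(P)$ is strongly $p$-embedded in $G/\mathrm{Inn}(P)$.

Let $A=P\cap T$. Choose $g\in G\setminus M$ with $|A:A\cap g(A)|$ minimal, and put
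$$B=g(A),\quad D=A\cap B,\quad Q=AB,\quad M'=gMg^{-1},\quad H=\langle \mathrm{Aut}_T(P),\,g\,\mathrm{Aut}_T(P)g^{-1}\rangle.$$
All $p$-elements of $M\cap M'$ are inner. The group $\mathrm{Aut}_T(P)$ is trivial on $A$ and on $P/A$, so $H$ is trivial on $D$ and on $P/Q$. If $A=B$, then $H$ is a $p$-group, and strong embedding puts it in $M\cap M'$, which is impossible. So $A\ne B$.

Since $A$ and $B$ are abelian and normal in $P$, we have $[Q,Q]\le D\le Z(Q)$. Also $P_0\le D$. Write additively
$$V=Q/D=\bar A\oplus\bar B,\qquad \bar A=A/D,\quad \bar B=B/D.$$
The two summands have the same finite order. Let $\Omega$ be the stabilizer of $D$ in $\mathrm{Aut}_{\mathcal F}(Q)$. Let $\bar\Omega$ and $R$ be the images of $\Omega$ and $P$ in $\mathrm{Aut}(V)$. The situation is symmetric in $A$ and $B$: replace $g$ by $g^{-1}$ and transport the conclusions along $g$.

**Step 2: a rigidity property.** Suppose $\gamma\in G$ normalizes $Q$ and $D$. By the choice of $g$, if $\gamma$ fixes a nonzero vector of $\bar A$ then $\gamma\in M$, and if it fixes a nonzero vector of $\bar B$ then $\gamma\in M'$.

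Apply (F2) to $\Omega$, and in this step identify subgroups with their images under $\chi$. Then $S_1=N_S(Q)\cap N_S(D)$ induces a Sylow $p$-subgroup of $\Omega$. We have $C_{S_1}(V)\le P$. Otherwise some element of $C_{S_1}(V)\setminus P$ would normalize $P$, and would induce a noninner $p$-element of $M\cap M'$. This proves the rest of (a), and also
$$C_{T/D}(B)=\bar A. \tag{1}$$

It follows that $\mathrm{Aut}_P(Q)$ is a Sylow $p$-subgroup of the preimage of $R$ in $\Omega$. By the Frattini argument, each element of $N_{\bar\Omega}(R)$ has a lift normalizing $\mathrm{Aut}_P(Q)$. By the extension axiom, this lift extends to an automorphism of $PC_S(Q)=P$. Consequently:

$(\ast)$ *A $p$-element of $N_{\bar\Omega}(R)$ that fixes a nonzero vector in each of $\bar A$ and $\bar B$ lies in $R$.*

**Step 3: transvections.** Regard $\mathrm{Hom}(\bar B,\bar A)$ as a subgroup of $\mathrm{Aut}(V)$ via $e\mapsto1+e$. Put
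$$E=\bar\Omega\cap\mathrm{Hom}(\bar B,\bar A),\qquad E'=\bar\Omega\cap\mathrm{Hom}(\bar A,\bar B).$$
The group $R$ normalizes $E$ and meets it trivially. By (1), $N_T(P)$ has nonzero image in the fixed group $E^R$. By $(\ast)$, every nonzero element of $E^R$ is an isomorphism $\bar B\to\bar A$. Taking one of order $p$ shows that $V$ is elementary abelian. Put $k=\dim\bar A$. For each nonzero $b\in\bar B^R$, evaluation at $b$ embeds $E$ in $\bar A$, since its kernel has no nonzero $R$-fixed element. In particular $\dim E\le k$.

The group $\bar B$ acts faithfully on $T/D$, because $N_T(P)$ induces an injective map $\bar B\to\bar A$. For a nonzero functional $f$ on $\bar B$, put
$$U_f=[C_{T/D}(\ker f)_0,\ \bar B].$$
By faithfulness, the $f$ with $U_f\ne1$ span $\bar B^*$. Every $z\in C_{U_f}(\bar B)$ lies in $\bar A$ by (1). It has the form $[u,x]$ with $u\in U_f$ and $f(x)=1$. Conjugation by $u$ then induces the map $z\otimes f:v\mapsto f(v)z$, so $z\otimes f\in E$.

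Choose such maps $e_i=z_i\otimes f_i\neq0$ with $f_1,\dots,f_k$ a basis of $\bar B^*$. They are independent, so they form a basis of $E$. Evaluating at $b$ shows that the $z_i$ form a basis of $\bar A$. Let $(x_i)$ be the basis of $\bar B$ dual to $(f_i)$. Then $E$ consists of the diagonal matrices, and its only elements of rank one are the multiples of the $e_i$.

Hence the $U_{f_i}$ are the only nontrivial $U_f$, and each has rank $p-1$. Also $R$ permutes the lines $\langle e_i\rangle$. Since $e_1$ is injective on $\bar B^R$, we have $\dim\bar B^R=1$, so $R$ permutes these lines transitively. After rescaling, $R$ permutes the bases $(x_i)$ and $(z_i)$ in the same way. Put $n=\sum e_i$, a generator of $E^R$. By symmetry, $E'$ is diagonal with respect to some pair of bases. Let $n'$ generate $E'^R$.

**Step 4: $RE$ is a Sylow $p$-subgroup of $\bar\Omega$.** For $e\in E$ and $1\ne r\in R$,
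$$\dim[V,er]\ \ge\ 2\dim[\bar A,r]\ \ge\ 2(p-1). \tag{2}$$
So all transvections in $RE$ lie in $E$. Let $\sigma\in\bar\Omega$ be a $p$-element normalizing $RE$. It normalizes $E$, and hence $\bar A=[V,E]$. Thus $\sigma(\bar B)$ is the graph of some $\beta:\bar B\to\bar A$. Multiplying $\sigma$ by an element of $E$, we may assume that $\beta$ has zero diagonal.

For each $r\in R$, some $er\in\sigma R\sigma^{-1}$ preserves this graph. This means $e+r\beta r^{-1}=\beta$, and comparing diagonals gives $e=0$. So $\sigma$ normalizes $R$. It fixes $\bar A^R$, and after multiplication by a power of $1+n$ it also fixes $\bar B^R$. By $(\ast)$ it then lies in $R$. This proves the claim.

Therefore distinct transvection subgroups lying in a common $p$-subgroup of $\bar\Omega$ commute and have independent centres. Transvections $1+z\otimes f$ and $1+z'\otimes f'$ generate a $p$-group whenever $f(z')f'(z)=0$. So, for transvections in $\bar\Omega$,
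$$f(z')=0\iff f'(z)=0. \tag{3}$$

**Step 5: $E'$ is diagonal in the same bases.** Let $t=1+x'\otimes f'$ be a transvection in $E'$. Suppose that $x'$ involves two basis vectors, say $f_1(x')f_2(x')\ne0$. By (3), $f'(z_1)f'(z_2)\ne0$. Choose $\mu\ne0$ such that $c=1+e_1+\mu e_2$ satisfies $f'((c-1)x')=0$. Then $c-1$ and $t-1$ generate a nilpotent algebra, so $\langle c,t\rangle$ is a $p$-group. It is nonabelian, since $c$ moves $\langle x'\rangle$.

Conjugate this group into $RE$. Then $t$ lands in $E$, so $c$ lands on some $er$ with $r\ne1$. Since $\dim[V,c]=2$, (2) forces $p=2$ and $r$ to be a transposition $(i\,j)$. Since $er$ is an involution with $\dim[V,er]=2$, we get $e\in\langle e_i+e_j\rangle$. Hence $c$ is conjugate to $r$.

By the form of $c$, there is then a transvection $s\in\bar\Omega$ with
$$[V,s]\le[V,r]\le C_V(r)\le C_V(s).$$
The group $\langle n,n'\rangle$ commutes with $r$ and is transitive on the three nonzero vectors of $[V,r]$. So three conjugates of $s$ have distinct but dependent centres. They generate a $2$-group, since they are trivial on $[V,r]$ and on $V/[V,r]$. This contradicts Step 4.

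Thus $x'$ is a multiple of some $x_i$, and $f'(z_j)=0$ for $j\ne i$ by (3). Putting $V_i=\langle z_i,x_i\rangle$, we obtain
$$\langle E,E'\rangle=\prod_i SL(V_i),$$
and $H$ acts as the diagonal copy of $SL_2(p)$. The kernel of this action of $H$ is a $p$-subgroup of $M\cap M'$, so it is inner.

**Step 6: lifting to $Q$.** Let $J\le\Omega$ consist of the elements trivial on $D$ and on $V$. It is a normal $p$-subgroup of $\Omega$, so $J\le\mathrm{Aut}_P(Q)$ by Step 2. Hence $[J,H]\le\mathrm{Inn}(Q)$. A nontrivial $p'$-element of $H$ is fixed-point-free on $J\le\mathrm{Hom}(V,D)$. So $J=[J,H]=\mathrm{Inn}(Q)$.

Let $Q_i$ be the preimage of $V_i$, and put $U_i=[T,x_i]$. Since $B$ centralizes $D$, Step 3 shows that $U_i$ has rank $p-1$ and centralizes $Q_j$ for $j\ne i$. The map $e_i$ is induced by some $u_i\in U_i$. By symmetry, all of $SL(V_i)$ is induced by elements of $\Omega$ that are trivial on $D$ and on the other $Q_j$. Among these choose a $p'$-element $\tau_i$ that acts on $V_i$ as $-1$ if $p$ is odd, and with order $3$ if $p=2$. Invariance of the commutator pairing under $\tau_i$ gives $[Q_i,Q_j]=1$ for $j\ne i$.

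Put $\Gamma_i=[Q,\tau_i]$. By coprime action, $\Gamma_iD=Q_i$, and $\Gamma_i\cap D=[Q_i,Q_i]$ has order at most $p$. Since $J=\mathrm{Inn}(Q)$, the group $\Gamma_i$ depends only on $V_i$. So it admits $SL(V_i)$ and $H$, and $P$ permutes the $\Gamma_i$. The action of $SL_2(p)$ gives the list in (c).

Finally, $\Gamma_i\cap T=[\Gamma_i,u_i][\Gamma_i,\Gamma_i]\le U_i$. This group equals $A\cap U_i$, because $A=(\Gamma_i\cap T)C_A(x_i)$ and $C_{U_i}(x_i)\le\Gamma_i$. ∎

## 4. Root subgroups

A *root* is a toral element $x\in S$ such that $[T,x]$ has rank $p-1$. By Theorem 3.1, roots exist unless $T$ is normal in $\mathcal F$.

Let $x$ be a root. By complete reducibility, the pointwise stabilizer of $C_x$ in $W$ normalizes $U_x$ and acts faithfully on it. Its Sylow $p$-subgroups therefore have order $p$. So $C_x$ is fully centralized, and $\mathcal F_x=C_{\mathcal F}(C_x)$ is a saturated system over $S^x=\langle x\rangle T^+$. Define
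$$S_x=\{y\in S^x : y\text{ is }\mathcal F_x\text{-conjugate into }U_x\}.$$

**Proposition 4.1.** *There are a group $\Gamma$ as in Theorem 3.1(c) and a group $C_x\le K\le T^+$ such that*
$$S_x=U_x\Gamma,\qquad S^x=S_xK,\qquad [S_x,K]=1,\qquad S_x\cap K=\Phi(\Gamma).$$
*The group $\Gamma K$ is centric in $\mathcal F_x$. Every toral element of $S^x$ lies in $S_xT$. The minimal nontoral subgroups of $S_x$ are the $U_x$-conjugates of $\Gamma$.*

*For odd $p$, there is $h\in\mathrm{Aut}_{\mathcal F}(S^x)$ of order $p-1$ that is trivial on $K$, normalizes $\Gamma$, has determinant $1$ on $\bar\Gamma$, and generates $\mathrm{Aut}(S_x/U_x)$.*

*Proof.* Write $U=U_x$ and $C=C_x$. By Lemma 2.1, $T$ is not normal in $\mathcal F_x$. Apply Theorem 3.1 to $N_{\mathcal F_x}(T)\subsetneq\mathcal F_x$. Then $k=1$ and $Q=\Gamma C$, where $\Gamma=\Gamma_1$. By Lemma 2.1 and Theorem 3.1(a), $\Gamma$ is not toral.

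Let $\tau\in H$ be a nontrivial $p'$-element whose image generates a normal subgroup of $SL_2(p)$, and put $K=C_P(\tau)$. Then $P=\Gamma K$, $[\Gamma,K]=1$ and $\Gamma\cap K=\Phi(\Gamma)$. Since $O_p(H)$ is inner, $H$ normalizes $K$.

Take $u\in N_U(P)\setminus P$. Then $[K,u]\le K\cap U\le\Phi(\Gamma)$, whereas $[y,u]\notin\Phi(\Gamma)$ for $y\in S^x\setminus T^+$. So $K\le T^+$.

The $p'$-elements of $H$ are trivial on $K$, and they generate a group transitive on the maximal subgroups of $\Gamma$. Every element of $U\Gamma\setminus U$ is $U$-conjugate into $\Gamma$. So for $y\in U\Gamma$ and $c\in K$, the product $yc$ is $\mathcal F_x$-conjugate to $vc$ for some $v\in U$. If $yc$ is toral, then $c\in T$ by Lemma 2.1. If $yc\in S_x$, then $c\in U$, because $\mathrm{Aut}_{\mathcal F_x}(T)$ normalizes $U$. Hence $S_x\cap PU=U\Gamma$.

It follows that $N_{S^x}(PU)$ normalizes $U\Gamma$. The subgroups of $U\Gamma$ not contained in $U$ form a chain up to $U$-conjugacy. Also $\mathrm{Aut}_{U\Gamma}(\Gamma)$ is a Sylow $p$-subgroup of $\mathrm{Aut}(\Gamma)$. So
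$$N_{S^x}(PU)\le UN_{S^x}(\Gamma)=U\Gamma C_{S^x}(Q)\le PU.$$
Thus $PU=S^x$, which proves everything except the existence of $h$.

For odd $p$, choose an element of order $p-1$ in $H$ that normalizes $\Gamma\cap T$. It normalizes $\mathrm{Aut}_{S^x}(P)$, so it extends to $N_{S^x}(P)$. By Theorem 3.1(a), it extends to $PT=S^x$. Let $h$ be the $p'$-part of this extension. ∎

We call the $U_x$-conjugates of $\Gamma$ *root subgroups*. Note that $U_x\cap C_x\le\Phi(\Gamma)$. Let $\Lambda(\Gamma)$ be the set of $p'$-automorphisms of $\Gamma$ with determinant $1$ on $\bar\Gamma$.

**Lemma 4.2.** *To each $\mathcal F$-conjugate $\Gamma$ of a root subgroup one can attach $K_\Gamma\le C_S(\Gamma)$, with $\Gamma K_\Gamma=\Gamma C_S(\Gamma)$ and $\Gamma\cap K_\Gamma=\Phi(\Gamma)$, such that the following hold.*

*(a) Each $\lambda\in\Lambda(\Gamma)$ extends to an $\mathcal F$-automorphism of $\Gamma K_\Gamma$ that is trivial on $K_\Gamma$.*

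*(b) If $\Gamma\le X$ and $\varphi\in\mathrm{Hom}_{\mathcal F}(X,S)$, then $\varphi(X\cap K_\Gamma)=\varphi(X)\cap K_{\varphi\Gamma}$.*

*(c) $K_\Gamma$ contains $C_S(\Gamma)_0$. It also contains each element of $C_S(\Gamma)$ fixed by an $\mathcal F$-morphism that normalizes $\Gamma$ and is fixed-point-free on $\bar\Gamma$.*

*Proof.* We first find a fully centralized conjugate that is a root subgroup. Let $\Gamma\le S_x$ be a root subgroup, and choose $\psi:\Gamma C_x\to S$ with $\psi\Gamma$ fully centralized. The group $\psi\Gamma$ is nontoral and consists of toral elements. By Lemma 2.1, it contains a root $y$ with $C_y=\psi C_x$. Extend $\psi^{-1}|_{C_y}$ to an isomorphism $\chi:S^y\to S^x$. Then $\chi\psi$ lies in $\mathcal F_x$, so $\chi\psi\Gamma$ is a minimal nontoral subgroup of $S_x$. Hence $\psi\Gamma$ is a root subgroup in $S_y$.

So assume that $\Gamma\le S_x$ is fully centralized, and put $X=\Gamma C_S(\Gamma)$. Consider the $\mathcal F$-automorphisms of $X$ that normalize $\Gamma$ and are trivial on $X/\Gamma$. By the extension axiom, their restrictions form a normal subgroup of $\mathrm{Aut}_{\mathcal F}(\Gamma)$. This subgroup contains $\mathrm{Aut}_{S_x}(\Gamma)$, since
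$$[N_{U_x}(\Gamma),C_S(\Gamma)]\le C_{U_x}(x)\le\Gamma.$$
It therefore contains $\Lambda(\Gamma)$. If $\Gamma$ is extraspecial, put $K_\Gamma=C_S(\Gamma)$. A $p'$-extension of $\lambda$ of the above kind is trivial on $K_\Gamma$ by coprime action. For other conjugates $\Gamma'$, map $\Gamma'C_S(\Gamma')$ into $X$.

Now let $\Gamma$ be abelian. Let $\tau$ be such a $p'$-extension of $-1$, or of an element of order $3$ if $p=2$. Then $X=\Gamma\times K_\Gamma$ with $K_\Gamma=C_X(\tau)$.

We claim that for $\Gamma\le X_1\le X$, an $\mathcal F$-automorphism of $X_1$ that is trivial on $\Gamma$ and on $X_1/\Gamma$ is the identity. We may assume that $X_1$ is fully normalized in $C_{\mathcal F}(\Gamma)$. These automorphisms form a normal $p$-subgroup of its automizer there, so they are induced by $X$. Hence they preserve $X_1\cap K_\Gamma$, and the claim follows.

Thus each $\lambda$ has a unique extension to $X_1$ that lies in $\mathcal F$ and is trivial on $X_1/\Gamma$. The same holds for all conjugates of $\Gamma$, and this defines $K_\Gamma$ for them. Since $\langle\tau|_\Gamma\rangle$ is normal in $\mathrm{Aut}(\Gamma)$, uniqueness gives (a) and (b). By (b), the projection $\pi_\Gamma:C_S(\Gamma)\to\Gamma$ with kernel $K_\Gamma$ commutes with $\mathcal F$-morphisms. This gives (c). ∎

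In particular, $K=K_\Gamma\cap S^x$ in Proposition 4.1.

**Lemma 4.3.** *Let $\Gamma_1,\dots,\Gamma_k$ be root subgroups with $\Gamma_j\le K_{\Gamma_i}$ for $i\ne j$. Let $\lambda_i\in\Lambda(\Gamma_i)$ and $R\le S$. Assume that $R\le\bigcap K_{\Gamma_i}$, or that all $\Gamma_i$ are extraspecial and $R$ permutes the pairs $(\Gamma_i,\lambda_i)$. Then some $\mathcal F$-automorphism of $\Gamma_1\cdots\Gamma_kR$ equals $\lambda_i$ on each $\Gamma_i$ and is trivial on $R$.*

We call these automorphisms *standard*.

*Proof.* The first case follows from Lemma 4.2(a). In the second, put $\Gamma=\prod\Gamma_i$. After applying a morphism defined on $N_S(\Gamma)$, we may assume that $\Gamma$ is fully centralized. Lemma 4.2(a) gives a $p'$-automorphism $\alpha$ of the centric group $X=\Gamma C_S(\Gamma)$ that equals $\lambda_i$ on $\Gamma_i$ and is trivial on $C_S(\Gamma)$.

Since $\alpha$ commutes with $R$, it extends to $XR$, with $\alpha(r)\in rZ(X)$ for $r\in R$. We may take the extension to have order prime to $p$. It fixes $Z(X)$, so it fixes $R$. ∎

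Call a $p'$-automorphism $\alpha\in\mathrm{Aut}_{\mathcal F}(P)$ *elementary* if $P=\Gamma_1\cdots\Gamma_kR$, where

- the $\Gamma_i$ are isomorphic root subgroups with pairwise orthogonal roots, and $\alpha|_{\Gamma_i}\in\Lambda(\Gamma_i)$;
- $R=C_P(\alpha)$ permutes the $\Gamma_i$;
- $K_{\Gamma_i}$ contains $N_R(\Gamma_i)$ and every $\Gamma_j$ with $j\neq i$.

**Theorem 4.4.** *$\mathcal F$ is generated by $N_{\mathcal F}(T)$ and the elementary automorphisms.*

*Proof.* Suppose they generate $\mathcal F_0\ne\mathcal F$, and apply Theorem 3.1. It suffices to show that the $\Gamma_i$ are root subgroups. Then the nontrivial $p'$-elements of $H$ are elementary, by Theorem 3.1 and Lemma 4.2(c). Together with $H\cap\mathrm{Aut}_S(P)$ they generate $H$, which contradicts $H\not\subseteq\mathcal F_0$.

Choose $x\in\Gamma_1\setminus T$. It is a root.

Suppose $\Gamma_1$ is not toral. Then all its conjugates act nontrivially on $T$. So $C_x$ maps onto the identity component of the centralizer of a fully centralized conjugate. Hence every $\mathcal F$-automorphism of $\Gamma_1$ extends to an automorphism of $\Gamma_1C_x$. Those having an extension trivial on $C_x$ form a normal subgroup containing $\mathrm{Aut}_T(\Gamma_1)$. This subgroup is therefore transitive on the maximal subgroups of $\Gamma_1$. So $\Gamma_1$ is a minimal nontoral subgroup of $S_x$, as required.

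Suppose instead that $\Gamma_1$ is toral. Then all $\Gamma_j$ are abelian. Choose a root subgroup $\Gamma^*$ containing an element $xc$ with $c\in C_x$. It is extraspecial, since otherwise it would lie in the toral group $\Gamma_1C_x$. For $j\ne1$, the group $\Gamma_j$ centralizes $x$ and so normalizes $S_x$. Thus
$$[xc,\Gamma_j]\le S_x\cap U_j=U_1\cap U_j\le\Gamma_1\cap\Gamma_j=1.$$
So $c$, $D$, $\Gamma_1\cap T$ and $\Gamma_2,\dots,\Gamma_k$ all centralize $\Gamma^*$. By Lemma 4.2(a), some morphism fixes them and moves $xc$ into $U_1$. The image of $Q$ then centralizes $U_1D$, which has larger rank than $P$. This contradicts Theorem 3.1(a). ∎

## 5. The identity component

For $p=2$, put $N_x=S_x$. For odd $p$, lift $h$ from Proposition 4.1 to an element of order $p-1$ in $N$, and put
$$N_x=S_x\langle h\rangle=O^p(S^x\langle h\rangle).$$
This does not depend on the choices. Indeed, by (F1) and (F4), an element of $N$ that normalizes $S^x$ and centralizes $\Gamma K$ lies in $S^x$, and all choices of $\Gamma$ are $U_x$-conjugate.

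The image $W_x$ of $N_x$ in $W$ centralizes $C_x$, and $W_x\cong N_x/U_x$. It has order $2$ if $p=2$. For odd $p$ it is a Frobenius group of order $p(p-1)$, and $N_x$ is generated by $p'$-elements.

By Proposition 4.1, $x$ centralizes $T^+/T$. So for $c\in C_N(T)$, the commutator $[c,x]$ is trivial on $T$ and on $T^+/T$, and hence lies in $T^+$. Thus $S^x$ is the unique Sylow $p$-subgroup of $\langle x\rangle C_N(T)$. It follows that each $N$-conjugate of $N_x$ is determined by the subgroup of order $p$ in its image in $W$, and that
$$[N_x,C_N(T)]\le N_x\cap C_N(T)=U_x. \tag{4}$$

We extend the word *root* and the notation $S_x,N_x,W_x$ to all $N$-conjugates. We identify two roots if they generate the same subgroup of $W$. The *components* are the connected components of the graph that joins nonorthogonal roots. Put
$$N^\circ=\langle T,N_x : x\text{ a root}\rangle\trianglelefteq N,\qquad W^\circ=\langle W_x : x\text{ a root}\rangle,\qquad S^\circ=S\cap N^\circ.$$
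Let $\mathcal F^\circ\subseteq\mathcal F$ be the system over $S^\circ$ generated by conjugation in $N^\circ$ and by the standard automorphisms of subgroups of $S^\circ$. Let $Y$ be the intersection of $C_S(N^\circ)$ with the groups $K_\Gamma$ for all root subgroups $\Gamma\le S$.

**Proposition 5.1.**

*(a) $N^\circ/T\cong W^\circ$.*

*(b) $C_N(T)=T\,C_N(N^\circ)$ and $T^+=TY$.*

*(c) Abelian root subgroups $\Gamma,\Gamma'$ with orthogonal roots and $\Gamma'\le K_\Gamma$ belong to different components.*

*(d) $\mathcal F^\circ$ is saturated and has the form stated in Theorem B(c). Every element of $S^\circ$ is $\mathcal F^\circ$-conjugate into $T$.*

This is proved in §6 for $p=2$ and in §8 for odd $p$.

**Proof of Theorem B.** Let $\alpha$ be an elementary automorphism of $P$. Then $[P,\alpha]\le S^\circ$, and the restriction of $\alpha$ to $P\cap S^\circ$ is standard. This is clear if the $\Gamma_i$ are extraspecial. If they are abelian, then $R\cap S^\circ$ normalizes each of them by Proposition 5.1(c), because $N^\circ$ preserves each component.

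*Toral elements.* The group $S^\circ T^+$ is the preimage of $W^\circ$ in $S$. By Theorem 4.4 it is strongly closed. So every toral element has the form $sy$ with $s\in S^\circ$ and $y\in Y$. By Lemma 4.3, each generator of $\mathcal F^\circ$ extends in $\mathcal F$ by the identity on $Y$. By Proposition 5.1(d), $sy$ is therefore conjugate to $ty$ for some $t\in T$. Lemma 2.1 gives $y\in T$. Hence $S^\circ$ is exactly the set of toral elements, and it is strongly closed.

*Morphisms defined on $T$.* We claim that every $\mathcal F$-morphism $\varphi$ defined on a group $T\le X\le S^\circ$ is induced by $N$. We may assume that $\varphi X$ is fully normalized. Choose $n\in N$ inducing $\varphi|_T$. By Proposition 5.1(a), $nXn^{-1}=\varphi X$, and $\varphi c_n^{-1}$ is trivial on $T$ and on $\varphi X/T$. Such automorphisms form a normal $p$-subgroup of $\mathrm{Aut}_{\mathcal F}(\varphi X)$, so they are induced by $S$. This proves the claim.

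*Normality.* By the claim, $\mathrm{Aut}_{\mathcal F}(S^\circ)$ is induced by $N_N(S^\circ)$, so it permutes the generators of $\mathcal F^\circ$. The Frattini condition follows from Theorem 4.4, the first paragraph, the claim, and $N=N_N(S^\circ)N^\circ$. Finally, $C_S(S^\circ)=Z(S^\circ)Y$, and morphisms of $\mathcal F^\circ$ extend by the identity on $Y$. So $\mathcal F^\circ$ is normal.

*Minimality.* Let $\mathcal E$ be a normal subsystem containing $T$. By the Frattini condition, $\mathcal E$ and $\mathcal F$ have the same toral subgroups. So they have the same $S^\circ$, the same groups $S_x$ and the same root subgroups. By Lemma 4.2(c), they have the same standard automorphisms inside $S^\circ$.

They also have the same groups $W_x$, since $h|_T$ is determined modulo $\langle x\rangle$ by its action on $S_x/U_x$ and on $C_{U_x}(x)$. By the Frattini condition they have the same $W^\circ$. By the claim and Proposition 5.1(b), a morphism on a group $T\le X\le S^\circ$ is determined up to $T$-conjugation by its restriction to $T$. Hence $\mathcal F^\circ=\mathcal E^\circ\subseteq\mathcal E$. Taking $\mathcal E=\mathcal F^\circ$ gives $(\mathcal F^\circ)^\circ=\mathcal F^\circ$. ∎

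## 6. The prime 2

The first lemma is the classical argument for braid relations in torus normalizers. We use it at all primes.

**Lemma 6.1.** *Let $M\trianglerighteq T$ act on $T$ through a finite group. Suppose that each reflection $\sigma$ of order $2$ in that group is equivariantly assigned a subgroup $R_\sigma\le M$ that maps onto $\langle\sigma\rangle$ with kernel $U_\sigma=[T,\sigma]$. Let $y\in R_\sigma$ and $y'\in R_{\sigma'}$ lift $\sigma$ and $\sigma'$, and let $\sigma\sigma'$ have order $m\in\{2,3,4,6\}$. Then the two alternating products of $y,y'$ of length $m$ differ by an element of $U_\sigma\cap U_{\sigma'}$. This group is trivial unless $m=p$.*

*Proof.* Write the products as $yw$ and $wy''$, with $y''\in\{y,y'\}$. The element $wy''w^{-1}$ lifts $\sigma$ and lies in $R_\sigma$. So the quotient of the two products lies in $U_\sigma$, and by symmetry in $U_{\sigma'}$.

The rotation $\sigma\sigma'$ fixes $U_\sigma\cap U_{\sigma'}$, while its nontrivial powers of order prime to $p$ are fixed-point-free on $U_\sigma U_{\sigma'}$. So the intersection is trivial unless $m$ is a power of $p$. If $m=4$ and $p=2$, the lattice of $U_\sigma U_{\sigma'}$ is $\mathbb Z_2[i]$. The two subtori correspond to a unit $v$ and to $(1+i)v$, which are distinct modulo $2$. ∎

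For the rest of this section, $p=2$.

**Lemma 6.2.** *Let $\Gamma=\langle a,x\rangle$ and $\Gamma'=\langle b,y\rangle$ be root subgroups of $S$, with $x,y$ orthogonal, $a\in U_x$ and $b\in U_y$. Then one of the following holds.*

*(1) $\Gamma'\le K_\Gamma$ and $\Gamma\le K_{\Gamma'}$.*

*(2) $\Gamma\cong\Gamma'$, $ya\in K_\Gamma$, $xb\in K_{\Gamma'}$, and a third root centralizes $C=C_T(x,y)_0$.*

*Proof.* The groups $S_x$ and $S_y$ normalize each other, so $[x,y]\in U_x\cap U_y\le\Phi(\Gamma)\cap\Phi(\Gamma')$. If $[x,y]\ne1$, both groups are quaternion, $ya$ centralizes $\Gamma$, and $xb$ centralizes $\Gamma'$.

Suppose $[x,y]=1$. If $\Gamma\le K_{\Gamma'}$, a morphism trivial on $\Gamma$ sends $y$ to $b\in K_\Gamma$, and so $\Gamma'\le K_\Gamma$. The converse is symmetric. If (1) fails, both groups are therefore abelian and $\pi_\Gamma(y)\ne1$. This element is fixed by $N_{U_x}(\Gamma)$, so it is $a$. Likewise $\pi_{\Gamma'}(x)=b$.

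It remains to find a third root when (1) fails. Identify $\Gamma\Gamma'/\Phi(\Gamma)$ with the group of even subsets of $\{1,\dots,5\}$ by
$$a=\{1,2\},\quad x=\{2,5\},\quad b=\{3,4\},\quad y=\{4,5\}.$$
Lemma 4.2(a) gives automorphisms of $\Gamma\Gamma'C$ that are trivial on $C$ and act as $(1\,2\,5)$ and $(3\,4\,5)$. These permutations generate $A_5$. So some $\mathcal F$-automorphism of odd order is trivial on $C$ and acts as $(1\,2\,3)$. It fixes $X=\langle ab\rangle C$ pointwise and moves $a$ out of $T$.

Apply Theorem 3.1 to the centralizer of a fully centralized $W$-conjugate of $X$. This gives a root $v$ centralizing $X$ such that $\langle v\rangle X$ is $N$-conjugate to a toral subgroup of $S$. If $v$ gave the same reflection as $x$, then $v\in S_xT$, and the toral group $\langle v\rangle XC_x$ would contain a conjugate of $\Gamma$. This is impossible. The same applies to $y$. ∎

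**Proof of Proposition 5.1 for $p=2$.** The roots give a conjugation-invariant generating set of reflections of $W^\circ$, so they give all its reflections. Mark each reflection by $x^2\in U_x$, where $x\in S_x\setminus U_x$. If this element is trivial, the root subgroups are abelian and $T=U_x\times C_x$. So we have a marked reflection torus in the sense of [DW].

By [DW, Proposition 7.4], every such marked torus is that of some $G\times\mathrm{DI}(4)^m$. Let $\mathcal F'$ be the fusion system of this $2$-compact group. By (F5), our constructions attach the same marked torus to $\mathcal F'$. Indeed, the root subgroups of $G$ lie in its rank one subgroups $SU(2)$ or $SO(3)$, and the lattice of $\mathrm{DI}(4)$ allows only one marking. As is well known, the roots with trivial marking are the short roots of direct factors $SO(2n+1)$ of $G$, with $n\ge1$.

*The group $N^\circ$.* Present the Weyl group of $G$ by its Coxeter presentation. The Weyl group $G_{24}$ of $\mathrm{DI}(4)$ has a presentation on three reflections of order $2$ whose other relations have the form $(\sigma\sigma')^l=1$, where $l\in\{3,4\}$ and $\sigma,\sigma'$ are conjugates of generators [ST]. Add commutation relations between the factors. Lift each generator $s_i$ to an element $x_i$ of its group $S_x$.

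Each relation $(\sigma\sigma')^l=1$, written as a braid relation, holds for these lifts. For $l\ge3$ this is Lemma 6.1. For $l=2$ it is Lemma 6.2, because the relevant plane contains no third root.

These relations, the values of $x_i^2$ and the action on $T$ present a group that maps onto $N^\circ$ and whose quotient by $T$ is $W^\circ$. So they present $N^\circ$. This proves (a), and shows that $N^\circ$ and its subgroups $S_x$ depend only on the marked torus. We may thus regard $\mathcal F'$ as a system over $S^\circ$, with torus normalizer $N^\circ$ and with the same root subgroups as $\mathcal F$.

*Proof of (c).* Let $x,y$ be distinct short roots of one factor $SO(2n+1)$, and use the notation of Lemma 6.2. We may assume that all four roots of their plane lie in $S$. Two long root subgroups generate $Q_8\circ Q_8\le SO(4)$. This group contains $a$ and a $T$-conjugate of $xy$ as noncentral involutions. By Lemma 4.3, $a$ and $xy$ are $\mathcal F$-conjugate.

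In case (1) of Lemma 6.2, $xy$ would also be conjugate to $ab$. Then $a$ and $ab$ would be $W$-conjugate. But $W$ permutes the involutions in the tori $U_v$ of the roots with trivial marking, and these involutions are linearly independent. So case (2) holds, which proves (c).

*Proof of (d).* Let $\Gamma\le S_x$ be an abelian root subgroup. We show that the projections $\pi,\pi':C_{S^\circ}(\Gamma)\to\Gamma$ defined by $\mathcal F$ and $\mathcal F'$ agree. Both commute with $N^\circ$-conjugation, so we may assume that $C_{S^\circ}(\Gamma)$ is a Sylow subgroup of $M=C_{N^\circ}(\Gamma)$. By the focal subgroup theorem for $M/C_x$, both extend to homomorphisms $M\to\Gamma$.

By Steinberg's fixed point theorem, $M$ is generated by $\Gamma C_x$ and the groups $S_y$ with $y$ orthogonal to $x$. Conjugate such an $S_y$ into $S^\circ$ within $M$. Lemma 6.2 and the proof of (c) compute both $\pi$ and $\pi'$ on $S_y$ from the marked torus alone. So $\pi=\pi'$.

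Thus $\mathcal F$ and $\mathcal F'$ have the same standard automorphisms inside $S^\circ$. By (c) for $\mathcal F'$, the elementary automorphisms of $\mathcal F'$ are standard. Lemma 4.3 and Theorem 4.4 give $\mathcal F'=\mathcal F^\circ$.

*Proof of (b).* The root lines of the generators $s_i$ are independent. So $t\mapsto([t,x_i])_i$ maps $T$ onto $\prod U_{x_i}$. By (4), each element of $C_N(T)$ therefore acts on $N^\circ$ as an element of $T$ does.

Let $c\in C_S(N^\circ)$. For an abelian root subgroup $\Gamma\le S_x$, the element $\pi_\Gamma(c)$ lies in $U_x$. Whether it is trivial depends only on the factor $SO(2n+1)$ containing $\Gamma$. If it is nontrivial, multiply $c$ by the element $\mathrm{diag}(-1,\dots,-1,1)\in Z(N^\circ)$ of that factor. After these corrections, $c\in Y$. ∎

## 7. The Weyl groups for odd $p$

**Proposition 7.1.** *Let $p$ be odd. Let $X$ be generated by the groups $W_x$ for a connected set of roots, and let $V$ be the sum of their commutator spaces in the $\mathbb Q_p$-representation of $W$ attached to $T$. If $p^2$ divides $|X|$, then $X$ acts on $V$ as one of these reflection groups:*

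- *$\Sigma_n$ or $G(m,m,n)$, with $n\ge2p$, $m\ge2$ and $p\nmid m$;*
- *$W(E_8)$, with $p\le5$;*
- *$W(F_4)$, $W(E_6)$ or $W(E_7)$, with $p=3$.*

*Proof.* We may assume that the set of roots is $X$-invariant. Put $d=\dim V$, so $d\ge2(p-1)$. The space $[V,x]$ is absolutely irreducible under $W_x$, and $W_x$ is trivial on $C_V(x)$. By connectedness, $V$ is absolutely irreducible. In the same way, $V$ is irreducible over $\mathbb Q_p$ under the subgroup $X_1$ generated by the roots. Scalars in $X$ have order dividing $p-1$.

If $p=3$, then $W_x\cong\Sigma_3$ is generated by reflections. By [CE], $X$ is a Weyl group or $G_{12}=GL_2(3)$. The result follows, since $W(B_n)$ is not generated by reflection subgroups $\Sigma_3$. Assume now that $p\ge5$, and extend scalars to $\mathbb C$.

*The imprimitive case.* Suppose $X$ permutes two or more blocks transitively. Assume first that $X_1$ fixes all blocks. Its constituents are Galois conjugate, so $x$ acts nontrivially on every block. Then $\langle h\rangle$ is transitive on the blocks, by irreducibility of $[V,x]$. As $h$ is trivial on $C_V(x)$, this forces $C_V(x)=0$, a contradiction.

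So some root moves a block. Then the blocks are lines, and each root is diagonal or acts as a $p$-cycle. Let $\Delta$ be the diagonal subgroup of $X$. Roots in a common $p$-group are equal or orthogonal, so $O_p(\Delta)$ centralizes $X_1$. By Schur's lemma, its nontrivial elements have no fixed vectors, so no root is diagonal. Then $X_1$ is transitive on the lines, so $O_p(\Delta)$ is scalar and hence trivial. Thus $n=d\ge2p$.

A transitive group generated by $p$-cycles is primitive, and $h$ is an odd permutation. Jordan's theorem gives $X/\Delta=\Sigma_n$.

Let $\mu_m$ be generated by the ratios of entries of elements of $\Delta$. Then $[\Delta,X]$ is the diagonal subgroup of $G(m,m,n)$. Modulo $\mu_m^n$, the group $X$ is a central extension of $\Sigma_n$ by scalars. The action of a line stabilizer on its line shows that this extension splits over $A_{n-1}$. Since $n\ge10$, it splits over $A_n$. Rescale the basis so that this $A_n$ consists of permutation matrices modulo $\mu_m^n$. Then $X\le\mathbb C^\times G(m,1,n)$.

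Each element of $W_x$ has a diagonal entry $1$ and is diagonally conjugate to a permutation matrix. So $X=G(m,m,n)$, and $m\ge2$ by irreducibility.

*Reduction in the primitive case.* A root has $p-1$ simple eigenvalues, and its eigenvalue $1$ has multiplicity at least $d/2$. It is not a tensor product of two matrices of size at least $2$. For neither factor could be scalar, so neither could have a repeated eigenvalue, and this would give $d/2\le\sqrt d$. Its trace $d-p$ exceeds $d/2^{p-1}$, so it does not permute $p$ tensor factors cyclically.

If $X$ normalized an irreducible $r$-group of symplectic type in $X$, then $d$ and $d-p>1$ would be powers of $r$. Then $r=p$, which is excluded by the order of the scalars. By Clifford theory, $X$ therefore has an irreducible quasisimple normal subgroup $L$.

Roots lie in $[X,X]$. A prime $p\geq 5$ divides the order of the derived group of $\mathrm{Out}(L/Z(L))$ only for $PSL_n^{\pm}(q)$ with $p\mid(n,q\mp1)$ [GLS, §2.5]. So either all roots lie in $L$, or $L$ has noncyclic Sylow $p$-subgroups.

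*There are two orthogonal roots.* Otherwise $\langle x\rangle$ is the only root in a Sylow $p$-subgroup $P$ of $X$. It is then strongly closed, and $P=\langle x\rangle\times C_P([V,x])$. If $x\notin L$, then $x$ is isolated in $L\langle x\rangle$ and $p$ divides $|L|$. The $Z_p^*$-theorem [GLS, 7.8.3] makes $x$ central modulo $O_{p'}(L\langle x\rangle)$, which is absurd. So $x\in L$.

By [FF, Theorem 1.2], a strongly closed subgroup of order $p\ge5$ in a simple group either is a Sylow subgroup or lies in the Frattini subgroup of one. So $\langle x\rangle$ is a Sylow subgroup of $L$. Then all roots are $L$-conjugate and $X=LW_x$. This contradicts $p^2\mid|X|$.

*The case $d\le3(p-1)$.* Now $L$ has noncyclic elementary abelian Sylow $p$-subgroups. If $L/Z(L)=A_n$, then $n\ge2p$ and $d\le3(n-2)/2$, so $V$ is the natural module of dimension $n-1$. In all other cases $p\le23$, for these reasons.

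- For sporadic groups, $p\le13$.
- In characteristic $p$, we have $L/Z(L)=PSL_2(p^f)$ with $f\ge2$. Then $d\ge(p^2-1)/2$, so $p=5$.
- Let $L$ be of Lie type in another characteristic, with parameter $q$ and absolute rank $l$. Then $p$ divides $\Phi_e(q)$ for a repeated cyclotomic factor of the order polynomial [GLS, §4.10]. So $p<2q^{l/2}$. If $p>13$, the bounds of [LS] give $d\ge(q^l-1)/2$. Hence $p^2-4<24(p-1)$.

Thus $d\le66$, and the tables of [HM] apply. Among the nonalternating quasisimple groups with noncyclic Sylow $p$-subgroups, faithful irreducible characters with $2(p-1)\le d\le3(p-1)$ occur only for $p=5$. The groups are $2.\Omega_8^+(2)$ in degree $8$, and
$$SL_2(25),\quad Sp_4(5),\quad PSU_3(4),\quad 2.G_2(4),\quad 6.Suz$$
in degree $12$. In degree $12$, the rational character values on elements of order $5$ are $2$ and $-3$, whereas a root has trace $7$.

So $[R,R]\le X\le\mathbb C^\times R$, where $R=\Sigma_{d+1}$ or $W(E_8)$. These inclusions force $X=R$. To see this, write $h=\lambda r$ with $r\in R$. Then $r$ normalizes $\langle x\rangle$ and acts on $C_V(x)$ as $\lambda^{-1}$. For $\Sigma_{d+1}$, the element $r$ fixes a nonzero vector there, so $\lambda=1$. For $W(E_8)$, we have $\lambda=\pm1$ and $-1\in R$. So $h\in R$, and $\det h=-1$.

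*The general primitive case.* The graph of roots is connected and not complete. So it has a path of three roots whose ends are orthogonal. By the cases already treated, their groups $W_x$ generate a reflection group. Hence the reflections of $X$ generate a nontrivial normal subgroup $R$. Since $X$ is primitive, $R$ is irreducible and has no noncentral abelian characteristic subgroup. As $d\ge8$, [ST] gives $R=\Sigma_{d+1}$ or $W(E_8)$. The previous paragraph gives $X=R$. ∎

## 8. Odd primes, and the proof of Theorem A

Let $p$ be odd. For each component $i$, let $W_i$, $N_i$ and $T_i$ be generated by its groups $W_x$, $N_x$ and $U_x$. Put $S_i=S\cap N_i$ and $T_*=C_T(W^\circ)_0$. Then $W^\circ=\prod W_i$. Call $i$ *large* if $p^2\mid|W_i|$, and *small* otherwise.

### The group $N^\circ$

The groups $H_1(W_i;\mathbb Z)$ and $H_2(W_i;\mathbb Z)$ have order prime to $p$. For $H_1$, this holds because $W_i$ is generated by $p'$-elements. For $H_2$, either the Sylow $p$-subgroups are cyclic, or Proposition 7.1 applies. In the latter case, Schur multipliers of Weyl groups are $2$-groups, and $G(m,m,n)$ is an extension of $\Sigma_n$ by a $p'$-group.

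By (4), $C_{N^\circ}(T)$ is nilpotent. Its $p'$-part is normal in $N$, so it centralizes $T^+$ and is trivial. Thus $N^\circ/T$ is a central extension of $W^\circ$ by a $p$-group. It splits and is generated by $p'$-elements, so $N^\circ/T=W^\circ$. This proves Proposition 5.1(a).

The same argument gives $N_i/T_i=W_i$. For $i\ne j$, the group $[N_i,N_j]$ lies in the central $p$-subgroup $T_i\cap T_j$. It is trivial because $N_i$ is generated by $p'$-elements. So $N^\circ$ is the central product of $T_*$ and the $N_i$.

### Large components

In each group of Proposition 7.1, let $x$ have order $p$, with $U_x$ of rank $p-1$. The pointwise stabilizer of $C_x$ is $\Sigma_p$, and it lies in a reflection subgroup $\Sigma_{p+1}$. The reflection character of $\Sigma_{p+1}$ has defect zero, so its lattices are free over $\mathbb Z_p\langle x\rangle$. Hence $U_x\cap C_x=C_{U_x}(x)\ne1$, and $\Sigma_p$ fixes this group. Thus root subgroups are extraspecial, and $W_x$ is the normalizer of $\langle x\rangle$ in $\Sigma_p$.

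All such $x$ are roots. Indeed, the subgroups $\langle x\rangle$ form one class, except in $W(F_4)$. There they form two classes, and the groups $W_x$ of either class generate only $W(D_4)$.

Next, $H^1(W_i;T_i)=H^2(W_i;T_i)=0$ (compare [An]). For $G(m,m,n)$, the diagonal $p'$-subgroup has no fixed points. For Weyl groups, $H^1$ vanishes because $t\mapsto([t,s])_s$ maps $T_i$ onto the product of the groups $[T_i,s]$ over the simple reflections. For $H^2$, apply Lemma 6.1 to an extension, with $R_\sigma$ generated by the involutions lifting $\sigma$. When $m=p=3$, the group $U_\sigma\cap U_{\sigma'}$ is both inverted and fixed by $\sigma$, so it is trivial in that case too. So involutions lifting the simple reflections split the extension.

Let $\mathcal E_i$ be the fusion system of the connected $p$-compact group with Weyl group $W_i$ acting on $T_i$. Its torus normalizer is isomorphic to $N_i$ as an extension. The isomorphism matches the groups $N_x$, since each is $O^p$ of the preimage of $W_x$. So we may regard $\mathcal E_i$ as a system over $S_i$, with the same root subgroups as $\mathcal F$. By Theorem 4.4, it is generated by $N_i$ and standard automorphisms.

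### Small components

Here $S_i=T_i\langle x\rangle$. Fix a root subgroup $\Gamma\le S_i$, and put $K=K_\Gamma\cap S_i$ and $Q=\Gamma K$. Let $\mathcal E_i$ be generated by $\mathcal N=\mathcal F_{S_i}(N_i)$ and by $\Lambda(\Gamma)$, acting on $Q$ trivially on $K$.

**Lemma 8.1.** *$\mathcal E_i$ is saturated, and every element of $S_i$ is $\mathcal E_i$-conjugate into $T_i$.*

*Proof.* Drop the index $i$. The system $\mathcal N$ is saturated [BLO1, §8]. By Proposition 4.1, $K\le Z(S)\cap T$. For $y\in Q\setminus T$, the centralizer of $yK$ in $S/K$ is $Q/K\cong C_p^2$.

An element of $N$ that conjugates an element of $S\setminus T$ into $S$ normalizes $S$ and $K$, and sends $Q$ to a $T$-conjugate. If it conjugates an element of $Q\setminus T$ into $Q$, then it normalizes $Q$.

Put $A=Q\cap T$, $B=\mathrm{Aut}_N(Q)$ and $G=\langle\Lambda(\Gamma)\rangle B$. The finite group $G$ is transitive on the lines of $Q/K$, and the stabilizer of $A$ is $B$. Every element of $S\setminus T$ is $T$-conjugate into $Q$, so the second assertion follows. There are three kinds of subgroups $X\le S$, each closed under $\mathcal E$-conjugacy.

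*(1) $X$ lies neither in $T$ nor in a $T$-conjugate of $Q$.* All morphisms on $X$ lie in $\mathcal N$. So some conjugate is fully automized and receptive.

*(2) $XK$ is $T$-conjugate to $Q$.* Say $XK=Q$. Then $Q\le N_S(X)\le N_S(Q)$, and every morphism on $X$ is an element of $G$ followed by a $T$-conjugation. Choose $X$ in its class so that $\mathrm{Aut}_S(Q)$ contains a Sylow $p$-subgroup of $N_G(X)$. Then $X$ is fully automized.

Let $\gamma\in G$ map $X'$ to $X$, and let $N_\gamma$ be the subgroup in the extension axiom for $\gamma|_{X'}$. If $N_\gamma\le Q$, then $\gamma$ is the required extension. Otherwise $\gamma$ normalizes the transvection group induced by $N_S(Q)$ on $Q/K$. Then $\gamma\in B$, and it extends to $S$. So $X$ is receptive.

*(3) All other $X$.* If $X\le T$, let $j_X$ be the inclusion. Otherwise let $j_X=\gamma c_t:X\to A$, for suitable $t\in T$ and $\gamma\in G$. In both cases $j_X$ extends to $N_S(X)$.

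Two elements of $G$ sending a given line to $A/K$ differ by an element of $B$, and $G$ acts on $K$ as $B$ does. It follows that the coset $Wj_X$ is independent of choices, and that $Wj_{\varphi X}\varphi=Wj_X$ for every generator $\varphi$ of $\mathcal E$. So every morphism $X'\to T$ lies in $Wj_{X'}$. Hence a conjugate in $T$ that is fully normalized in $\mathcal N$ is fully automized and receptive in $\mathcal E$.

For the continuity axiom, an increasing union has the same kind as almost all its terms. In case (1), use continuity in $\mathcal N$. In cases (2) and (3), conjugate source and image into $Q$ or $T$, and use the finiteness of $G$ or $W$. Now apply (F2). ∎

### Proof of Proposition 5.1(b)–(d)

Part (c) holds because abelian root subgroups occur only in small components, and these contain no orthogonal roots.

For (b), let $c\in C_N(T)$. By (4), it acts on $N_i$ through a cocycle $W_i\to T_i$. This is a coboundary when $i$ is large. When $i$ is small, its value at $x$ lies in $U_x=[T_i,x]$. So its class vanishes on a Sylow $p$-subgroup, and hence vanishes. Thus $c\in TC_N(N^\circ)$.

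Since $h$ is fixed-point-free on $\bar\Gamma$, Lemma 4.2(c) gives
$$C_S(N_i)\le K_\Gamma\quad\text{for all root subgroups }\Gamma\le S_i. \tag{5}$$
So $Y=C_S(N^\circ)$, and (b) follows.

For (d), consider the multiplication map $T_*\times\prod S_i\to S^\circ$. By (5) and Lemma 4.3, its kernel is central in $\mathcal F_{T_*}(T_*)\times\prod\mathcal E_i$. Let $\mathcal F'$ be the quotient system over $S^\circ$. It is saturated by (F3), and all its elements are toral.

By (5) and Lemma 4.3, each generator of $\mathcal E_i$ extends in $\mathcal F^\circ$ by the identity on the other factors. So $\mathcal F'\subseteq\mathcal F^\circ$. Conversely, $\mathcal F'$ contains the conjugations by $N^\circ$ and has the same root subgroups as $\mathcal F$. By Lemma 4.2(c), it has the same groups $K_\Gamma\cap S^\circ$. Lemma 4.3 for $\mathcal F'$ gives $\mathcal F^\circ\subseteq\mathcal F'$. ∎

### Proof of Theorem A

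By simplicity and Theorem B, $\mathcal F=\mathcal F^\circ$. The factors of a central product are normal subsystems, and the nontrivial factors in our decomposition are infinite. So there is only one. This proves the dichotomy and the statement for $p=2$.

Let $p=3$, and let $\mathcal F$ consist of one small component. Since $\Gamma$ has exponent $3$, the extension $N$ splits over $T$ by Gaschütz's theorem. The group $N_x$ is $O^3$ of the preimage of $W_x$. Root subgroups are extraspecial exactly when $W_x$ fixes $C_{U_x}(x)$, and $K=C_T(W_x)$. So $\mathcal F$ is determined by the action of $W$ on $T$ and the class of subgroups $W_x\cong\Sigma_3$.

The group $W$ is a reflection group generated by the $W_x$. So it is $G_{12}$ or a Weyl group other than $W(G_2)$. Let $\mathcal F'$ be the system of the connected $3$-compact group with the same $W$ and $T$.

If $W\ne G_{12}$, the pointwise stabilizer of $C_x$ is $\Sigma_3$. Then $\mathcal F'$ has the same groups $W_x$. They generate $W$, so $\mathcal F'=(\mathcal F')^\circ\cong\mathcal F$.

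If $W=G_{12}$, its lattice is unique, and $N_W(\langle x\rangle)\cong\Sigma_3\times C_2$ contains exactly two subgroups $\Sigma_3$. Each normally generates $W$. So there are at most two systems. One is $\mathcal F'$. The other is the example of [GLR], which is simple, has Weyl group $GL_2(3)$, and comes from no $3$-compact group. ∎
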